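\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title{Oil and water with unequal step laws:\\ limit shapes and continuously varying growth exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Place $n$ particles of each of $k\ge2$ species at the origin of $\Z^d$, $d\ge 2$. A site holding every species \textbf{fires} one particle of each, and each species steps according to its own symmetric finite range law. We prove a shape theorem and identify the scaling limit of the odometer as the solution of a fully nonlinear elliptic equation. The growth exponent is not universal: already for two species with nearest neighbor steps it takes every value in $(0,\frac1{d+2}]$. In the plane, if oil steps horizontally with probability $p\le\frac12$ and water with probability $1-p$, the exponent is $2\arcsin\sqrt p\,/(\pi+4\arcsin\sqrt p)$. The limit shape is a disk at $p=\frac12$ and approaches a square as $p\to0$.
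\end{abstract}

\section{Introduction and Main Results}

Oil and water is an abelian network in which particles move only in the presence of particles of another species. Candellero, Ganguly, Hoffman and Levine \cite{CGHL} studied it in order to learn whether abelian networks with several species can behave in essentially different ways from those with one. They let both species take simple random walk steps, proved bounds at the spatial scale $n^{1/3}$ on $\Z$, and conjectured a spherical cluster of radius $n^{1/(d+2)}$ on $\Z^d$.

In the definition of Bond and Levine \cite{BL}, each species has its own set of edges. We keep this freedom, and find that the growth exponent then depends continuously on the local rule.

Fix $d\ge2$, $k\ge2$ and symmetric, finitely supported probability measures $p_1,\dots,p_k$ on $\Z^d\setminus\{0\}$, each charging all nearest neighbors of $0$. Start with $n$ particles of each species at the origin. A site with at least one particle of every species \textbf{fires}: for each $i$, one particle of species $i$ takes an independent step with law $p_i$. Eventually no site can fire. The \textbf{odometer} $u_n(x)$ counts the firings at $x$, and the \textbf{cluster} is $S_n=\{u_n>0\}$. The processes for different $n$ are coupled as in Section~\ref{s.def}. We say that the cluster has \textbf{exponent} $\chi$ and \textbf{limit shape} $\Omega$ if $\Omega$ is a deterministic bounded open neighborhood of $0$ and, almost surely, for every $\eps\in(0,1)$ and all large $n$,
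\[
(1-\eps)n^{\chi}\,\Omega\cap\Z^d\ \subset\ S_n\ \subset\ (1+\eps)n^{\chi}\,\Omega .
\]

Our first result treats an exactly solvable family. In the \textbf{planar model} with parameter $p\in(0,\frac12]$, two species take symmetric nearest neighbor steps in $\Z^2$. An oil step is horizontal with probability $p$, and a water step is horizontal with probability $1-p$.

\begin{theorem}\label{t.planar}
The planar model has a limit shape $\Omega_p$, with exponent
\[
\chi(p)=\frac{2\arcsin\sqrt p}{\pi+4\arcsin\sqrt p}.
\]
The set $\Omega_{1/2}$ is a disk. As $p\to0$, suitable dilates of $\Omega_p$ converge to $[-1,1]^2$ in the Hausdorff metric.
\end{theorem}

Thus $\chi(\frac12)=\frac14$ and $\chi(\frac14)=\frac15$. For every other rational $p$ the exponent is transcendental, by the theorems of Niven and Gelfond--Schneider.

To state the general result, define for symmetric matrices $Q$
\[
F(Q)=\min_{1\le i\le k}\tr(A_iQ),\qquad\text{where } A_i=\tfrac12\sum_e p_i(e)\,ee^{T}.
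\]
Armstrong, Sirakov and Smart \cite[Theorem 3]{ASS} proved the following for every uniformly elliptic, positively homogeneous $F$. The nonconstant solutions of $F(D^2f)=0$ in $\R^d\setminus\{0\}$ that are bounded below near $0$ and bounded above near $\infty$ form a single family $\{a\Phi+b:a>0,\ b\in\R\}$. The \textbf{fundamental solution} $\Phi$ can be chosen homogeneous of some degree $-\alpha\neq0$ with $\alpha\Phi>0$, or else so that $\Phi(tz)=\Phi(z)-\log t$, in which case we set $\alpha=0$.

\begin{theorem}\label{t.main}
Let $R_n=n^{1/(4+\alpha)}$. Almost surely,
\[
R_n^{-4}\,u_n(\lfloor R_nz\rfloor)\to w(z)\qquad\text{locally uniformly in }\R^d\setminus\{0\}.
\]
Here $w$ is the unique nonnegative continuous function of bounded support that solves
\begin{equation}\label{e.pde}
H(D^2w,\sqrt w)=0
\end{equation}
in $\R^d\setminus\{0\}$ in the viscosity sense and satisfies $w/\Phi\to c_*$ at the origin. The deterministic operator $H$ and constant $c_*>0$ are constructed in Sections~\ref{s.hom} and~\ref{s.source}. The cluster has exponent $1/(4+\alpha)$ and limit shape $\Omega=\{w>0\}\cup\{0\}$, and $\overline\Omega\subset\theta\Omega$ for every $\theta>1$.
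\end{theorem}

For two simple random walks this contains the scaling limit conjectured in \cite[Section 7]{CGHL} for $d\ge2$, with the dimensional constants given in Remark~\ref{r.srw}. The next result shows that this case is an extreme one.

\begin{theorem}\label{t.range}
The exponent is at most $\frac1{d+2}$, with equality if and only if $A_1,\dots,A_k$ are all proportional. For every $d\ge2$, each number in $(0,\frac1{d+2}]$ is the exponent of a model with two species and nearest neighbor steps.
\end{theorem}

Finally we describe where the particles stop. Let $\eta_{i,n}(x)$ be the final number of particles of species $i$ at $x$.

\begin{theorem}\label{t.mass}
Suppose that the $A_i$ are not all proportional. Almost surely, for each $i$:
\begin{itemize}
\item[(i)] $\eta_{i,n}/n$ converges in $\ell^1(\Z^d)$ to a deterministic probability measure $\mu_i$, and $\mu_i(|x|>r)\asymp r^{d-2-\alpha}$ as $r\to\infty$.
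\item[(ii)] If $r_n\to\infty$ and $r_n/R_n\to0$, then for every $f\in C_c^\infty(\R^d\setminus\{0\})$,
\[
\frac{r_n^{\alpha+2-d}}{n}\sum_x f(x/r_n)\,\eta_{i,n}(x)\to c_*\int f\,\tr(A_iD^2\Phi).
\]
\end{itemize}
In the planar model with $p<\frac12$, the density in (ii) is positive exactly on $\{|z_2|>|z_1|\}$ for oil, and exactly on $\{|z_1|>|z_2|\}$ for water.
\end{theorem}

So the cluster is built by a vanishing fraction of the particles, and at every intermediate scale the oil and water separate into sectors.

\subsection{Related models and earlier work}

For internal DLA \cite{LBG} and the abelian sandpile \cite{PS}, the radius $n^{1/d}$ is dictated by conservation of mass. The prediction of \cite{CGHL} has the same origin: about $R^2$ particles stop at each of about $R^d$ sites. In Theorem~\ref{t.main} the exponent is instead determined by a nonlinear eigenvalue problem.

Candellero, Stauffer and Taggi \cite{CST} proved that oil and water fixates at all densities on vertex-transitive graphs. Both \cite{CGHL} and \cite{CST} rely on the fact that the number of oil-water pairs is a supermartingale. This is false for unequal step laws, and we do not use it. We do borrow two ideas from \cite[Section 6]{CGHL}: replacing the used part of a stack by a part of deterministic length, and expressing the expected configuration as the Laplacian of the expected odometer.

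Viscosity solutions were brought to sandpiles by Pegden and Smart \cite{PS}, and stochastic homogenization by Bou-Rabee \cite{BR}. Section~\ref{s.hom} follows the general scheme of homogenization for fully nonlinear equations \cite{CSW}. It uses the perturbed test functions of Evans \cite{E} and concentration of approximate correctors, as in \cite{AL}. An additional difficulty here is that the noise depends on the unknown function. Walks that choose among several step laws are studied in \cite{PPS,AZ}, and the latter paper relates them to exponents of nonlinear equations. Powers of $\Phi$ are used as barriers in \cite{ASS}. For the regularity theory of Bellman equations with two operators in the plane, see \cite{CDS}.

\subsection{Main ideas behind the proofs}

Let $L_i$ be the generator of the walk with steps $p_i$. At the end of the process each site lacks some species, so
\[
\min_i\big(n\delta_0+L_iu_n+Z_i\big)=0,
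\]
where the noise $Z_i$ has size about $\sqrt{u_n}$. Without noise the decaying solution is $nG$, where $G(x)$ is the least expected number of visits to $0$ by a walker who starts at $x$ and may choose among the $p_i$ at each step. When $\alpha>0$ we show that $G\sim c_*\Phi$. The noise becomes relevant when $\sqrt{u_n}\approx u_n/|x|^2$, that is, when $n|x|^{-\alpha}\approx|x|^4$. This gives the scale $R_n$.

At that scale the noise is locally Gaussian, and it homogenizes to \eqref{e.pde}. We must then show that it acts as an absorption, and that no thin tentacles grow out of the limit shape. Both facts come from one observation. Since $L_1$ and $L_2$ commute, the odometer cancels from $L_2\eta_{1,n}-L_1\eta_{2,n}$, leaving only noise. Thus wherever there is noise, some particles must be left behind.

\subsection{Outline}

Section~\ref{s.def} defines the model and Section~\ref{s.prelim} collects basic estimates. Section~\ref{s.hom} derives \eqref{e.pde}, Section~\ref{s.source} determines the singularity at the origin, and Section~\ref{s.outer} rules out tentacles. The theorems are proved in Sections~\ref{s.proof} and~\ref{s.planar}. Section~\ref{s.open} lists open questions.

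\section{Rigorous definition of the model}\label{s.def}

\subsection{Stacks and the odometer equation}

Let $X^i_{y,m}$, for $1\le i\le k$, $y\in\Z^d$ and $m\ge1$, be independent with laws $p_i$. At the $m$th firing of $y$, a particle of species $i$ moves to $y+X^i_{y,m}$. We use the same stacks for every $n$.

The process fixates almost surely. Indeed, suppose that species $1$ keeps stepping by $e_1$ and species $2$ by $-e_1$. Then a given particle of species $1$ and a given particle of species $2$ are fired together at most once. So from any configuration, fixation occurs within $n^2$ firings with probability at least $c^{n^2}$. By the abelian property \cite{BL}, $u_n$ and $\eta_{i,n}$ do not depend on the order of firings.

Put
\[
L_if(x)=\sum_ep_i(e)\big(f(x+e)-f(x)\big),\qquad \LL f=\min_iL_if .
\]
Let $M_y(m)$ be the vector with coordinates
\[
M^i_{y,e}(m)=\sum_{j\le m}\big(\mathbf 1\{X^i_{y,j}=e\}-p_i(e)\big).
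\]
For $v:\Z^d\to\N$ set $Z_i^v(x)=\sum_eM^i_{x-e,e}(v(x-e))$ and $|Z^v|=\max_i|Z_i^v|$. After each site $y$ has fired $v(y)$ times, the configuration of species $i$ is $n\delta_0+L_iv+Z_i^v$. Therefore
\begin{equation}\label{e.odo}
\eta_{i,n}=n\delta_0+L_iu_n+Z_i^{u_n}\ge0,\qquad \min_i\big(L_iu_n+Z_i^{u_n}\big)=-n\delta_0 .
\end{equation}

\subsection{Notation and constants}

Let $\ell\ge1$ bound the lengths of all steps, and let $p_{\min}=\min_{i,j}p_i(e_j)$. We write $D_r(z)$ for the open ball in $\R^d$ and $B_r(x)=D_r(x)\cap\Z^d$, omitting the center when it is $0$. For finite $B\subset\Z^d$, let $B^+$ be the set of sites within distance $\ell$ of $B$, and let
\[
\|g\|_B=\Big(|B|^{-1}\sum_{y\in B}|g(y)|^d\Big)^{1/d}.
\]
Constants $c,C$ are deterministic and may change from line to line. An almost sure statement about sequences holds on a single event, so the sequences may depend on the stacks.

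\section{Preliminary estimates}\label{s.prelim}

\subsection{The noise}

For an interval $I\subset\N$ let $\omega_y(I)=\max_{m,m'\in I}|M_y(m)-M_y(m')|$.

\begin{lemma}\label{l.noise}
There is a constant $C$ such that the following hold almost surely.
\begin{itemize}
\item[(i)] For some random $C_1<\infty$, we have $|M_y(m)|\le C_1\sqrt{m\log(2+m+|y|)}$ for all $y$ and $m$.
\item[(ii)] For every $K$ and all large $r$, we have $\|\omega_\cdot(I)\|_{B_r(x)}\le C\sqrt{|I|}$ whenever $|x|\le r^K$ and $I\subset[0,r^K]$. In particular, for such $x$, if $m\ge1$ and $v\le\min(m,r^K)$ on $B_r(x)^+$, then $\|Z^v\|_{B_r(x)}\le C\sqrt m$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from Hoeffding's inequality and Borel--Cantelli. For (ii) it suffices to take integer $r$. The variables $(\omega_y(I)/\sqrt{|I|})^d$ are i.i.d.\ in $y$, and by Doob's inequality each of their moments is bounded uniformly in $I$. By the Marcinkiewicz--Zygmund inequality, their average over $B_r(x)$ exceeds its mean by a fixed amount with probability $O(r^{-q})$, for every $q$. Sum over the polynomially many pairs $(x,I)$ and apply Borel--Cantelli.
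\end{proof}

\subsection{Controlled walks}

A \textbf{policy} is a map $\sigma:\Z^d\to\{1,\dots,k\}$. The operator $L_\sigma f(x)=L_{\sigma(x)}f(x)$ generates an irreducible Markov chain $X_t$, which is a martingale. The constants below are uniform in $\sigma$.

\begin{lemma}\label{l.lin}
Let $B=B_r(x)$ with $x\in\Z^d$ and $r\ge1$, and let $\tau$ be the exit time from $B$.
\begin{itemize}
\item[(i)] For all $y$, we have $\E_y\sum_{t<\tau}|g(X_t)|\le C(d,\ell)\,p_{\min}^{-1}\,r^2\|g\|_B$.
\item[(ii)] If $f(x)=\max_{B^+}f$ and $L_\sigma f\ge h-|g|$ on $B$ for a constant $h>0$, then $h\le C\|g\|_B$.
\item[(iii)] If $L_\sigma f=g$ on $B$, then for $y,y'\in B_{r/2}(x)$,
\[
|f(y)-f(y')|\le C\big(|y-y'|/r\big)^{c}\Big(\max_{B^+}|f|+r^2\|g\|_B\Big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Parts (i) and (iii) are the discrete Aleksandrov and Krylov--Safonov estimates of Kuo and Trudinger \cite{KT}; see also \cite{La}. We recall the proof of (i) to track the constant. Let $f$ be its left side and $m=\max f$. If $|q|<m/(2r+\ell)$, then $f(y)-q\cdot y$ attains its maximum over $B^+$ at some $y\in B$. All second differences of $f$ at $y$ along steps of length at most $\ell$ are nonpositive, and $L_\sigma f(y)=-|g(y)|$. So $q_j$ lies in the interval $[f(y+e_j)-f(y),\,f(y)-f(y-e_j)]$, which has length at most $|g(y)|/p_{\min}$. Comparing volumes gives $(m/r)^d\le C(d,\ell)\sum_B(|g|/p_{\min})^d$.

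For (ii), the bound $r^2\le\E_x|X_\tau-x|^2\le\ell^2\E_x\tau$ and part (i) give
\[
0\ge\E_xf(X_\tau)-f(x)\ge hr^2/\ell^2-Cr^2\|g\|_B .\qedhere
\]
\end{proof}

If $\sigma$ attains the minimum in $\LL g$, then $L_\sigma(f-g)\ge\LL f-\LL g$. Hence $\LL$ satisfies the comparison principle on finite sets, and also on their complements for functions tending to $0$ at infinity.

\subsection{The fundamental solution}

Since $F$ is concave, the Evans--Krylov theorem \cite[Chapter 6]{CC} gives $\Phi\in C^{2,\gamma_0}_{\rm loc}(\R^d\setminus\{0\})$ for some $\gamma_0>0$.

\begin{lemma}\label{l.alpha}
We have $\alpha\ge d-2$, with equality if and only if the $A_i$ are all proportional. If $\alpha>d-2$, then none of the nonnegative functions $\tr(A_iD^2\Phi)$ vanishes identically.
\end{lemma}

\begin{proof}
Fix $i$ and choose linear coordinates in which $A_i=I$. Then $\Delta\Phi\ge0$. The Laplacian of the spherical mean of $\Phi$ is a positive multiple of $(\alpha-d+2)r^{-\alpha-2}$. So $\alpha\ge d-2$, with equality exactly when $\tr(A_iD^2\Phi)\equiv0$. In that case $\Phi$ is the fundamental solution of each linear operator $\tr(A_iD^2)$, and its level sets determine each $A_i$ up to a scalar. The converse is clear.
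\end{proof}

\section{Scaling limit of the odometer equation}\label{s.hom}

\subsection{The effective operator}

Let $W_y=(W^i_{y,e})$, $y\in\Z^d$, be independent centered Gaussian vectors with the covariance of $M_0(1)$. Put $\zeta_i(x)=\sum_eW^i_{x-e,e}$. Given a symmetric matrix $Q$, a number $t\in\R$ and $r\ge1$, let $V_r$ solve
\begin{equation}\label{e.cell}
r^{-2}V_r=\min_i\,(L_iV_r+f_i)\quad\text{on }\Z^d,\qquad f_i=\tr(A_iQ)+t\zeta_i .
\end{equation}
For any data $f$ of polynomial growth, this equation has a unique solution of polynomial growth, by the contraction principle in a weighted supremum norm. Write $\delta=r^{-2}$ and $\Gamma_\sigma=\delta(\delta-L_\sigma)^{-1}$, the transition operator of the chain at an independent geometric time. Since $\delta V_r\le L_\sigma V_r+f_\sigma$, with equality for a minimizing policy,
\begin{equation}\label{e.rep}
\delta V_r=\min_\sigma\Gamma_\sigma f_\sigma .
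\end{equation}
We claim that
\begin{equation}\label{e.res}
\sup_\sigma\Gamma_\sigma|g|(x)\le C\sum_{j\ge1}e^{-cj}\|g\|_{B_{jr}(x)} .
\end{equation}
For a unit vector $e$ and small $c$, the process $(1+\delta)^{-s}\exp(c\,e\cdot(X_s-x)/r)$ is a supermartingale. So the exit time $\tau_j$ from $B_{jr}(x)$ satisfies $\E_x(1+\delta)^{-\tau_j}\le Ce^{-cj}$. Applying Lemma~\ref{l.lin}(i) on each time interval $[\tau_{j-1},\tau_j)$, with $\tau_0=0$, gives \eqref{e.res}.

\begin{lemma}\label{l.H}
The limit $H(Q,t)=\lim_{r\to\infty}r^{-2}\,\E V_r(0)$ exists, and
\begin{equation}\label{e.conc}
\PP\big(|r^{-2}V_r(x)-H(Q,t)|>\eps\big)\le e^{-r}
\end{equation}
for each $\eps>0$ and all large $r$. The function $H$ is Lipschitz, concave and positively homogeneous of degree one in $(Q,t)$. It is nonincreasing in $t\ge0$, and
\begin{equation}\label{e.ell}
H(Q,0)=F(Q),\qquad F(Q')\le H(Q+Q',t)-H(Q,t)\le-F(-Q').
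\end{equation}
Finally, $\kappa:=-H(0,1)\ge\frac14\E|L_2\zeta_1(0)-L_1\zeta_2(0)|>0$.
\end{lemma}

\begin{proof}
Since $d\ge2$, we have $\|g\|_{B_{jr}}\le Cr^{-1}\|g\|_{\ell^2}$. By \eqref{e.rep} and \eqref{e.res}, $\delta V_r(x)$ is a $C|t|/r$-Lipschitz function of $W$ for the $\ell^2$ distance. It is also the $L^1$ limit of the functions obtained by setting $W=0$ outside large balls. So Gaussian concentration applies. With $h_r=\delta\E V_r(0)$, the stationary field $g=\delta V_r-h_r$ has subgaussian tails on the scale $C|t|/r$.

Let $r'>r$, $\delta'=r'^{-2}$ and $U=g/\delta+h_r/\delta'$. Since $U-V_r$ is constant,
\[
\delta'U=\min_i\big(L_iU+f_i-(1-\delta'/\delta)g\big).
\]
Compare $U$ with $V_{r'}$ using \eqref{e.rep} and \eqref{e.res} at scale $r'$, and take expectations:
\[
|h_{r'}-h_r|\le C(\E|g(0)|^d)^{1/d}\le C|t|/r .
\]
This proves the existence of $H$ and \eqref{e.conc}.

The Lipschitz bound, concavity, homogeneity and \eqref{e.ell} follow from \eqref{e.rep} and \eqref{e.res}. Since $W$ and $-W$ have the same law, $H$ is even in $t$. Being concave, it is nonincreasing in $t\ge0$.

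For the last assertion take $Q=0$ and $t=1$. The fields $\xi_i=L_iV_r+\zeta_i-\delta V_r$ are nonnegative, and have mean $-h_r$ by stationarity. Since $L_1L_2=L_2L_1$,
\[
L_2\zeta_1-L_1\zeta_2=L_2\xi_1-L_1\xi_2+(L_2-L_1)g .
\]
Hence $\E|L_2\zeta_1(0)-L_1\zeta_2(0)|\le-4h_r+4\E|g(0)|\to4\kappa$. The Gaussians $L_2\zeta_1(0)$ and $L_1\zeta_2(0)$ are independent. With $q=L_2\delta_0$ and $X\sim p_1$, the first has variance $\sum_y\Var q(y-X)$. As $q(0)=-1$ and $q(2e_j)\ge0$,
\begin{equation}\label{e.var}
\Var q(e_j-X)\ge p_1(e_j)/2>0\qquad\text{for every }j.
\end{equation}
This completes the proof.
\end{proof}

Equation \eqref{e.pde} is uniformly elliptic, nonincreasing in $w$, and has no explicit dependence on position. It therefore satisfies the comparison principle \cite[Section 5.C]{CIL}: a continuous subsolution that lies below a continuous supersolution on the boundary of a bounded open set lies below it inside. We record three further properties.
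\begin{itemize}
\item[(P1)] If $w$ is a solution, so are its translates and $w_\theta(z)=\theta^4w(z/\theta)$ for $\theta>0$.
\item[(P2)] Since $H(Q,t)\le F(Q)$, the function $a\Phi$ with $a>0$ is a supersolution wherever it is positive.
\item[(P3)] Let $c_0=(\kappa/6\ell^2)^2$. If $w\ge0$ is a solution near $\overline{D_r(z)}$ and $w\le c_0r^4$ on $\partial D_r(z)$, then $w(z)=0$.
\end{itemize}
For (P3), note that $\psi(y)=c_0|y-z|^4$ is a supersolution. Indeed, \eqref{e.ell} gives $H(D^2\psi,\sqrt\psi)\le(6\ell^2c_0-\kappa\sqrt{c_0})|y-z|^2=0$.

\subsection{Homogenization}

The next result applies to all solutions of the discrete equation at once. This is how we handle the dependence between the odometer and the stacks.

\begin{prop}\label{p.hom}
Almost surely the following holds. Let $r_j\to\infty$ be integers, let $x_j\in\Z^d$ satisfy $|x_j|\le r_j^6$, and let $U\subset\R^d$ be open. Suppose that $v_j:\Z^d\to\N$ solves
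\begin{equation}\label{e.free}
\min_i\,(L_iv+Z_i^{v})=0
\end{equation}
on $(x_j+r_jU)\cap\Z^d$, and that the functions $w_j(z)=r_j^{-4}v_j(x_j+\lfloor r_jz\rfloor)$ are locally uniformly bounded in $U$. Then a subsequence of $(w_j)$ converges locally uniformly to a continuous viscosity solution of \eqref{e.pde} in $U$.
\end{prop}

\begin{proof}
For each rational $t\ge0$ and integer $r$, let $m_r=\lfloor t^2r^4\rfloor$. By the central limit theorem and boundedness of all moments, we can couple the stacks at $y$ to a copy of $W_y$, independently and identically over $y$, so that
\[
\E|r^{-2}M_y(m_r)-tW_y|^d\to0\qquad\text{as }r\to\infty.
\]
Realize these countably many couplings on one probability space, and define $\zeta$ and $V_r$ using the copy of $W$ attached to $(t,r)$. Apply the proof of Lemma~\ref{l.noise}(ii), and apply Borel--Cantelli to \eqref{e.conc}. Almost surely, for all rational $Q$ and $t\ge0$, and uniformly in $|x|\le r^7$,
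\begin{equation}\label{e.good}
\|r^{-2}M_\cdot(m_r)-tW_\cdot\|_{B_r(x)}\to0,\qquad r^{-2}V_r(x)\to H(Q,t).
\end{equation}
We work on this event and that of Lemma~\ref{l.noise}, and write $r=r_j$.

If $\sigma$ attains the minimum in \eqref{e.free}, then $L_\sigma v_j=-Z_\sigma^{v_j}$. Lemmas~\ref{l.noise}(ii) and~\ref{l.lin}(iii) therefore give a subsequence converging locally uniformly to a continuous function $w$.

Suppose that $w$ is not a subsolution. By continuity of $H$, there are a point $z\in U$ and a quadratic polynomial $P$ with rational Hessian $Q$ such that $w-P$ has a strict local maximum at $z$ and $H(Q,\sqrt{w(z)})=-3h<0$. Let $\eps>0$. Choose a rational $t\ge0$ and a small $\theta>0$ such that $H(Q,t)<-2h$, the maximum is strict over $\overline{D_{2\theta}(z)}\subset U$, and $|w-t^2|<\eps$ on this ball. Define
\[
T_j(x)=r^4P\big((x-x_j)/r\big)+r^2V_r(x).
\]
By \eqref{e.good}, in rescaled coordinates $r^{-4}(v_j-T_j)$ converges uniformly on this ball to $w-P-H(Q,t)$. So for large $j$ there is a site $y_j=x_j+rz+o(r)$ at which $v_j-T_j$ attains its maximum over $B^+$, where $B=B_{\theta r}(y_j)$.

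On $B$ we have $\min_i(L_iT_j+r^2t\zeta_i)=V_r\le-hr^2$. If $\sigma$ attains this minimum, then \eqref{e.free} gives
\[
L_\sigma(v_j-T_j)\ge hr^2-|Z^{v_j}-r^2t\zeta|\qquad\text{on }B.
\]
On $B^+$, the values of $v_j$ lie together with $m_r$ in a single interval of length at most $3\eps r^4$. Lemma~\ref{l.noise}(ii) and \eqref{e.good} yield
\[
\|Z^{v_j}-r^2t\zeta\|_B\le(C\sqrt\eps+o(1))\,r^2 .
\]
By Lemma~\ref{l.lin}(ii), $h\le C\sqrt\eps$. This is false for small $\eps$.

If $w$ is not a supersolution, reverse the inequalities and take $\sigma$ to attain the minimum in \eqref{e.free}. The same argument then applies to $T_j-v_j$.
\end{proof}

\section{The odometer near the source}\label{s.source}

Let $G_r$ solve $\LL G_r=-\delta_0$ in $B_r$, with $G_r=0$ elsewhere. Equivalently, $G_r(x)$ is the minimum over policies of the expected number of visits to $0$ before leaving $B_r$. It increases with $r$ and is largest at $0$.

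Call a sequence of pairs of integers $(n,\rho)$, both tending to infinity, \textbf{admissible with strength} $\lambda\in[0,1]$ if
\[
u_n=0\text{ outside }B_\rho,\qquad n\le N:=\rho^{4+\alpha},\qquad n/N\to\lambda .
\]
Along such a sequence we write $u=u_n$. Apply Lemmas~\ref{l.lin}(i) and~\ref{l.noise}(i) to $L_1u\ge-n\delta_0-|Z^u|$. They show that $m=\max u$ satisfies $m\le C\rho^2\big(N+C_1\sqrt{m\log(m+\rho)}\big)$. So eventually
\begin{equation}\label{e.crude}
\max u\le\rho^{7+\alpha},
\end{equation}
and Lemma~\ref{l.noise}(ii) applies to $u$ on balls of radius at least $c\sqrt\rho$.

The constant $c_*$ is defined in Lemma~\ref{l.green} when $\alpha>0$, and in Lemma~\ref{l.log} when $\alpha=0$. Once it is defined we replace $\Phi$ by $c_*\Phi$, so that $c_*=1$. When $\alpha=0$ we also add a constant to make $\Phi$ positive on $\overline{D_2}\setminus\{0\}$. With this normalization, the goal of the section is the following.

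\begin{prop}\label{p.source}
Almost surely, along every admissible sequence of strength $\lambda$, the functions $\rho^{-4}u(\lfloor\rho\,\cdot\rfloor)$ are locally uniformly bounded in $\R^d\setminus\{0\}$. Every subsequential limit $w$ satisfies $w/\Phi\to\lambda$ at the origin.
\end{prop}

\subsection{The case $\alpha>0$}

Fix $\gamma>0$ with $\alpha\gamma<\gamma_0$. For $a>0$ and $b\ge0$ define
\[
\Psi^{\pm}_{a,b}=a(\Phi\mp\Phi^{1+\gamma})\pm b\,\Phi^{1/2}.
\]

\begin{lemma}\label{l.barrier}
There are $s_0$ and $c>0$ such that, for $|x|\ge s_0$,
\begin{align*}
\LL\Psi^+_{a,b}(x)&\le-cb\,\Phi(x)^{1/2}|x|^{-2},\\
\LL\Psi^-_{a,b}(x)&\ge cb\,\Phi(x)^{1/2}|x|^{-2}\qquad\text{provided }b\le2a\Phi(x)^{1/2}.
\end{align*}
\end{lemma}

\begin{proof}
Write $\Psi^\pm=\varphi(\Phi)$. Taylor's formula and homogeneity give
\[
L_i\Psi^\pm=\varphi'(\Phi)\tr(A_iD^2\Phi)+\varphi''(\Phi)\,A_i\nabla\Phi\cdot\nabla\Phi+O\big((a\Phi+b\Phi^{1/2})|x|^{-2-\gamma_0}\big).
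\]
Under the hypotheses $\varphi'(\Phi)\ge0$, so the first term has minimum $0$ over $i$. Since $x\cdot\nabla\Phi=-\alpha\Phi$, the second term has sign $\mp$ and size at least $c(a\Phi^{1+\gamma}+b\Phi^{1/2})|x|^{-2}$. This dominates the error when $|x|$ is large.
\end{proof}

Enlarge $s_0$ so that $s_0\ge2\ell$ and $\Phi^\gamma\le\frac12$ on $\{|x|\ge s_0-\ell\}$. Let $\partial_s=B_s\setminus B_{s-\ell}$.

\begin{lemma}\label{l.green}
The limit $G=\lim_rG_r$ is finite and positive, and $G(x)/\Phi(x)$ converges to some $c_*\in(0,\infty)$ as $|x|\to\infty$. For $\mu\ge0$, the only solution of $\LL g=-\mu\delta_0$ that tends to $0$ at infinity is $\mu G$.
\end{lemma}

\begin{proof}
Comparison with $\Psi^+_{a,0}$ gives $G_r\le CG_r(0)\Phi$ outside $B_{s_0}$. If $G_r(0)\to\infty$, then a subsequential limit $g$ of $G_r/G_r(0)$ satisfies $\LL g=0$ and $g(0)=1$, and tends to $0$ at infinity. This contradicts the comparison principle. So $G$ is finite, $G\le C\Phi$ away from $0$, and $\LL G=-\delta_0$. Positivity follows from irreducibility, and uniqueness from comparison.

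For $s\ge s_0$, comparison outside $B_s$ gives
\[
\Big(\min_{\partial_s}\frac{G}{\Psi^-_{1,0}}\Big)\Psi^-_{1,0}\le G\le\Big(\max_{\partial_s}\frac G{\Psi^+_{1,0}}\Big)\Psi^+_{1,0}.
\]
Thus $G\asymp\Phi$. Also, as $s\to\infty$, the maximum and minimum of $G/\Phi$ over $\partial_s$ converge to the upper and lower limits of $G/\Phi$ at infinity.

By Lemma~\ref{l.lin}(iii), $s^\alpha G(\lfloor s\,\cdot\rfloor)$ has a locally uniform subsequential limit $g\asymp\Phi$. Touching by smooth functions and using Taylor's formula shows that $F(D^2g)=0$ in the viscosity sense. By the uniqueness theorem of \cite{ASS}, $g$ is a multiple of $\Phi$. Hence the upper and lower limits agree.
\end{proof}

Now normalize $\Phi$, and adjust $s_0$ accordingly. The next lemma shows that every limit $w$ satisfies $|w-\lambda\Phi|\le C\Phi^{1/2}$. It therefore proves Proposition~\ref{p.source} when $\alpha>0$.

\begin{lemma}\label{l.match}
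There is a constant $C$ such that, almost surely, the following holds along every admissible sequence. We have $u/N\to\lambda G$ pointwise. For every $\eps\in(0,1)$ there is $s$ such that eventually
\begin{equation}\label{e.match}
|u-\lambda N\Phi|\le N\big(\eps\Phi+C\rho^{-\alpha/2}\Phi^{1/2}\big)\qquad\text{outside }B_s .
\end{equation}
\end{lemma}

\begin{proof}
For $s_0\le|x|\le\rho$, let $B(x)=\{x\}$ if $|x|\le\sqrt\rho$, and $B(x)=B_{c_1|x|}(x)$ otherwise. Here $c_1<\frac12$ is so small that $\Phi^{1/2}$ varies by a factor of at most $4/3$ on $B(x)$. If $m\ge1$ and $u\le m$ on $B(x)^+$, then for large $\rho$
\[
\|Z^u\|_{B(x)}\le C\sqrt m\,(\rho/|x|)^2 .
\]
This follows from \eqref{e.crude}, using Lemma~\ref{l.noise}(i) when $|x|\le\sqrt\rho$ and Lemma~\ref{l.noise}(ii) otherwise. Suppose also that a function $f$ attains its maximum over $B(x)^+$ at $x$, and that $L_\sigma f(y)\ge cb\,\Phi(y)^{1/2}|y|^{-2}-|Z^u(y)|$ on $B(x)$. Then Lemma~\ref{l.lin}(ii) gives
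\begin{equation}\label{e.touch}
b\,\Phi(x)^{1/2}\le C\rho^2\sqrt m .
\end{equation}

\emph{Step 1: an upper barrier.} Fix $s\ge s_0$. Given $a>0$, put $\bar a=\max(a,N)$ and $b=b_0\rho^2\sqrt{\bar a}$, where $b_0$ is a large constant. We claim that for large $\rho$, uniformly in $a$,
\[
u\le\Psi^+_{a,b}\text{ on }\partial_s\quad\Longrightarrow\quad u\le\Psi^+_{a,b}\text{ outside }B_s .
\]
Otherwise $\theta=\max_{|x|\ge s}u/\Psi^+_{a,b}>1$ is attained at some $x\in B_\rho$. Since $\bar a\Phi(x)\ge c\rho^4$, we have $u\le\theta\Psi^+_{a,b}\le C\theta b_0\bar a\Phi(x)$ on $B(x)^+$. Take $f=u-\theta\Psi^+_{a,b}$, and let $\sigma$ attain the minimum in $\LL\Psi^+_{a,b}$. By \eqref{e.odo} and Lemma~\ref{l.barrier}, inequality \eqref{e.touch} applies with $\theta b$ in place of $b$. It gives $\theta b_0\le C\sqrt{\theta b_0}$, which is false for large $b_0$.

\emph{Step 2: the lattice scale.} Let $m_0=\max(N,\max_{B_{s_0}}u)$. Step 1, with $s=s_0$ and $a=Cm_0$, gives
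\[
u/m_0\le C\Phi+C\rho^{-\alpha/2}\Phi^{1/2}\qquad\text{outside }B_{s_0}.
\]
By Lemma~\ref{l.noise}(i), $Z^u/m_0\to0$ pointwise. So along any subsequence on which $n/m_0\to\mu$, Lemma~\ref{l.green} gives $u/m_0\to\mu G$. If $m_0/N\to\infty$ along a subsequence, then $\mu=0$ although $\max_{B_{s_0}}u/m_0=1$. Hence $m_0/N$ is bounded, and $u/N\to\lambda G$.

Since $G/\Phi\to1$, we may now choose $s$ such that eventually $u\le\Psi^+_{(\lambda+\eps)N,0}$ on $\partial_s$, and also $u\ge\Psi^-_{(\lambda-\eps)N,0}$ on $\partial_s$ if $\lambda>\eps$. Step 1 gives the upper bound on $u$ in \eqref{e.match}. In particular $u\le CN\Phi$ outside $B_{s-\ell}$, with $C$ independent of $\eps$.

\emph{Step 3: a lower barrier.} We may assume $\lambda>\eps$. Let $a=(\lambda-\eps)N$ and $b=b_1\rho^2\sqrt N$, where $b_1$ is a large constant. Suppose that $f=\Psi^-_{a,b}-u$ is positive at some $x\notin B_s$. Then $b<\frac32a\Phi(x)^{1/2}$, which forces $|x|\le\rho$ when $b_1$ is large. So we may choose $x$ to maximize $f$ outside $B_s$. As $f\le0$ on $\partial_s$, it also maximizes $f$ over $B(x)^+$.

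By the choice of $c_1$, we have $b\le2a\Phi^{1/2}$ throughout $B(x)$. Let $\sigma$ attain the minimum in \eqref{e.odo}. Lemma~\ref{l.barrier} and \eqref{e.touch}, with $m=CN\Phi(x)$, give $b_1\le C$. This is false for large $b_1$. Hence $u\ge\Psi^-_{a,b}$ outside $B_s$, which completes the proof of \eqref{e.match}.
\end{proof}

\subsection{The case $\alpha=0$}

By Lemma~\ref{l.alpha}, here $d=2$ and the $A_i$ are proportional. Before normalization, $\Phi=-\log|x|_*$, where $|x|_*^2=x\cdot A_1^{-1}x$.

\begin{lemma}\label{l.log}
There are numbers $c_r\to c_*\in(0,\infty)$ such that $G_r(x)=c_r\log\frac r{1+|x|}+O(1)$, uniformly in large $r$ and $x\in B_r$.
\end{lemma}

\begin{proof}
By Taylor's formula, $\pm L_i(\log|x|_*\pm|x|_*^{-1})\ge0$ for all $i$, outside some ball $B_{s_0}$. By optional stopping, under any policy the chain started at $x\in B_r\setminus B_{s_0}$ hits $B_{s_0}$ before leaving $B_r$ with probability $(\log(r/|x|)+O(1))/\log r$. In particular every policy is recurrent.

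The function $f=G_r(0)-G_r$ is nonnegative and vanishes at $0$. For a minimizing policy, $L_\sigma f=\delta_0$ in $B_r$. Hence $p_{\min}f(x\pm e_j)\le f(x)+1$, and $f$ is locally bounded uniformly in $r$. With $c_r=G_r(0)/\log r$, the hitting estimate gives
\[
G_r(x)=c_r\log\tfrac r{1+|x|}+O(1+c_r).
\]
Evaluating $f$ at a fixed distant site shows that $c_r$ is bounded. So each limit point $c$ of $(c_r)$ comes with a subsequential limit $g$ of $G_r-G_r(0)$ such that
\[
\LL g=-\delta_0,\qquad g=-c\log(1+|x|)+O(1).
\]
For a recurrent chain, a superharmonic function that is bounded below is constant. Thus $c>0$. If $(c',g')$ were another such pair with $c'>c$, choose $\theta\in(c/c',1)$. For a policy attaining the minimum in $\LL g$, we have $L_\sigma(g-\theta g')\le-(1-\theta)\delta_0$. But $g-\theta g'$ is bounded below, a contradiction. So $c_r$ converges.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.source} when $\alpha=0$]
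Let $m=\max|u-nG_\rho|$. Apply Lemma~\ref{l.lin}(i) once with the minimizing policy for $u$ and once with that for $G_\rho$. This gives $m\le C\rho^2\|Z^u\|_{B_\rho}$.

Where $|x|\asymp2^{-j}\rho$, Lemma~\ref{l.log} gives $u\le C(j+1)\rho^4+m$. Use Lemma~\ref{l.noise}(ii) on the dyadic annuli outside $B_{\sqrt\rho}$, and Lemma~\ref{l.noise}(i) inside that ball. We obtain
\[
\|Z^u\|_{B_\rho}^2\le C\sum_{j\ge0}4^{-j}\big((j+1)\rho^4+m\big)+CC_1^2\,\frac{\log^2\rho}{\rho}(\rho^4+m)\le C(\rho^4+m)
\]
for large $\rho$. It follows that
\begin{equation}\label{e.logmatch}
|u-nG_\rho|\le C\rho^4 ,
\end{equation}
and Lemma~\ref{l.log} completes the proof.
\end{proof}

\section{The outer bound}\label{s.outer}

Convergence of the odometer gives only $u_n=o(R_n^4)$ outside the limit shape. In this section we improve this to $u_n=0$.

\begin{lemma}\label{l.tent}
For all large integers $r$, all $n$ and all sites $x$ with $|x|\ge r$,
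\[
\PP\big(u_n\le r\text{ on }B_r(x),\ u_n(x)>0\big)\le e^{-c\sqrt r}.
\]
\end{lemma}

\begin{proof}
Always fire the first available site in a fixed enumeration of $\Z^d$. Stop at fixation, or just before some site of $B_r(x)$ would fire for the $(r+1)$st time. Let $v$ and $\eta_i$ be the odometer and configuration at this time, and let $\bar v=\E v$ on $B_r(x)$. On the event in the lemma $v=u_n$, so it suffices to bound $\bar v(x)$. Since $0\notin B_r(x)$, optional stopping gives
\[
L_i\bar v=\E\eta_i\ge0\qquad\text{on }B_{r-\ell}(x).
\]

For $y\in B_{r-4\ell}(x)$, follow the quantity $Y=(L_2\eta_1-L_1\eta_2)(y+e_1)$ through the process. It starts at $0$. A firing at $z$ changes it by a bounded amount, with conditional mean
\[
(L_2L_1\delta_z-L_1L_2\delta_z)(y+e_1)=0 .
\]
Only firings within distance $3\ell$ of $y$ affect it, so it is a martingale bounded by $Cr$. By \eqref{e.var}, each firing at $y$ contributes conditional variance at least $c$. With $L=L_1+L_2$, and using $\eta_i\ge0$, we get
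\[
\bar v(y)\le C\,\E Y^2\le Cr\,\E|Y|\le Cr\sum_{|z-y|\le2\ell}L\bar v(z).
\]

Let $\varphi(y)=e^{-a|y-x|}$ with $0<a\le1$. Symmetry of the steps and convexity of the norm give $L\varphi\le Ca^2\varphi$. Multiply the last display by $\varphi(y)$, sum over $y$, and sum by parts:
\[
\sum_{B_{r-4\ell}(x)}\varphi\bar v\le Cr\sum_{B_{r-2\ell}(x)}\varphi L\bar v\le Cra^2\sum_{B_{r-4\ell}(x)}\varphi\bar v+Cr^{d+2}e^{-ar}.
\]
Take $a$ to be a small multiple of $r^{-1/2}$. Then $\bar v(x)\le Cr^{d+2}e^{-c\sqrt r}$.
\end{proof}

\begin{prop}\label{p.dead}
Almost surely the following holds. Suppose that, along a sequence of pairs $(n,\rho)$ with $\rho\to\infty$ and $n\le\rho^{4+\alpha}$, the functions $\rho^{-4}u_n(\lfloor\rho\,\cdot\rfloor)$ tend to $0$ locally uniformly in an open set $U\subset\R^d\setminus\{0\}$. Then for each compact $J\subset U$, eventually $u_n=0$ on $\rho J\cap\Z^d$.
\end{prop}

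\begin{proof}
Let $\eps_0=\min(1,4^{-4}c_0)$. For all large integers $r$, all $|x|\le r^6$, and every solution $v$ of \eqref{e.free} in $B_r(x)$,
\begin{equation}\label{e.halve}
v\le\eps_0r^4\text{ on }B_r(x)\quad\Longrightarrow\quad v\le\eps_0(r/2)^4\text{ on }B_{r/2}(x).
\end{equation}
Otherwise Proposition~\ref{p.hom} would give a solution $w\le\eps_0$ of \eqref{e.pde} in $D_1$ that is positive somewhere in $\overline{D_{1/2}}$. This contradicts (P3).

Let $J'\subset U$ be a compact neighborhood of $J$. Eventually, for all sites $x\in\rho J'$, the hypothesis of \eqref{e.halve} holds with $r$ a power of two comparable to $\rho$. Apply \eqref{e.halve} repeatedly until $r\in(\frac12\rho^{1/5},\rho^{1/5}]$. This gives $u_n\le\rho^{4/5}$ on $\rho J'$.

By Borel--Cantelli, for all large $r$ the event in Lemma~\ref{l.tent} fails for every $n\le r^{2(4+\alpha)}$ and every $x$ with $r\le|x|\le r^2$. Taking $r=\lceil\rho^{4/5}\rceil$ completes the proof.
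\end{proof}

\section{Proofs of Theorems \ref{t.main} and \ref{t.mass}}\label{s.proof}

\subsection{Proof of Theorem \ref{t.main}}

\emph{Uniqueness.} Let $w$ and $w'$ be two solutions as in the theorem. For $\theta>1$, we have $w_\theta/w'\to\theta^{4+\alpha}>1$ at the origin. By (P1) and comparison, $w_\theta\ge w'$. Letting $\theta\downarrow1$ and exchanging the two functions gives $w=w'$.

\emph{Existence and convergence.} Let $\rho_n$ be the least integer $\rho\ge R_n$ such that $u_n$ vanishes outside $B_\rho$. Every subsequence of $(n,\rho_n)$ has an admissible subsequence, of some strength $\lambda$. By Propositions~\ref{p.source} and~\ref{p.hom}, along a further subsequence $\rho_n^{-4}u_n(\lfloor\rho_n\,\cdot\rfloor)$ converges to a solution $\tilde w$ of \eqref{e.pde} in $\R^d\setminus\{0\}$. This limit vanishes outside $D_1$, and $\tilde w/\Phi\to\lambda$ at the origin.

Suppose that $\lambda=0$. By (P2) and comparison, $\tilde w\le\eps\Phi$ in $D_2\setminus\{0\}$ for every $\eps>0$, so $\tilde w=0$. By Proposition~\ref{p.dead}, $u_n$ eventually vanishes outside $B_{\rho_n/2}$. Since $\rho_n/R_n\to\infty$, this contradicts the minimality of $\rho_n$.

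Thus $\lambda>0$, and $\rho_n/R_n\to\theta:=\lambda^{-1/(4+\alpha)}$ along the subsequence. So $R_n^{-4}u_n(\lfloor R_n\,\cdot\rfloor)\to\tilde w_\theta$, and $\tilde w_\theta/\Phi\to1$ at the origin. This proves the existence of $w$. By uniqueness the whole sequence converges. We have also shown that $\rho_n/R_n$ is bounded.

\emph{The shape.} The set $\Omega$ is bounded and open. Fix $\theta>1$. Choose $\delta>0$ so that $D_{2\delta}\subset\Omega$ and $w_\theta>w$ on $\partial D_\delta$. For all sufficiently small $y$, we have $w_\theta(\cdot+y)\ge w$ on $\partial D_\delta$, and hence outside $D_\delta$. So $\Omega+y\subset\theta\Omega$ for all small $y$, and $\overline\Omega\subset\theta\Omega$.

For the outer inclusion, apply Proposition~\ref{p.dead} with $\rho=\lceil R_n\rceil$ and $U=\R^d\setminus\overline\Omega$, and recall that $\rho_n/R_n$ is bounded.

For the inner inclusion, Lemma~\ref{l.match} when $\alpha>0$, or Lemma~\ref{l.log} and \eqref{e.logmatch} when $\alpha=0$, shows that eventually $u_n>0$ on $B_{\delta R_n}$, for some $\delta>0$. On the compact set $(1-\eps)\overline\Omega\setminus D_\delta$, the function $w$ is bounded away from $0$ and the convergence is uniform. \qed

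\begin{remark}\label{r.srw}
If all the $p_i$ are equal, taking expectations in \eqref{e.cell} gives $H(Q,t)=\tr(A_1Q)+t\,\E\min_i\zeta_i(0)$ for $t\ge0$. For two simple random walks, $\zeta_1(0)$ and $\zeta_2(0)$ are independent with variance $1-\frac1{2d}$. The limit problem becomes
\[
\Delta w=\sqrt{\frac{2d(2d-1)}{\pi}\,w}\;-\;2d\,\delta_0 .
\]
By uniqueness $w$ is radial, so $\Omega$ is a ball.
\end{remark}

\subsection{Proof of Theorem \ref{t.mass}}

By Lemma~\ref{l.alpha}, $\alpha>d-2\ge0$. Since $\rho_n\asymp R_n$, Lemma~\ref{l.match} shows that $u_n/n\to G$ pointwise. It also shows that $r_n^\alpha u_n(\lfloor r_n\,\cdot\rfloor)/n\to\Phi$ locally uniformly in $\R^d\setminus\{0\}$.

(i) By \eqref{e.odo} and Lemma~\ref{l.noise}(i), $\eta_{i,n}/n\to\mu_i:=\delta_0+L_iG\ge0$ pointwise. Let $\psi$ be a smooth radially nonincreasing function, equal to $1$ on $D_1$ and to $0$ outside $D_2$. Summation by parts gives
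\[
1-\sum_x\psi(x/r)\mu_i(x)=-\sum_xG\,L_i[\psi(\cdot/r)]=r^{d-2-\alpha}\Big(-\int\Phi\,\tr(A_iD^2\psi)+o(1)\Big).
\]
Since $\alpha>d-2$, integration by parts gives $-\int\Phi\,\tr(A_iD^2\psi)=\int(1-\psi)\tr(A_iD^2\Phi)$. This is positive by Lemma~\ref{l.alpha}. So $\mu_i$ has total mass one and the stated tail. Scheff\'e's lemma gives convergence in $\ell^1$.

(ii) Write $r=r_n$ and $m=nr^{-\alpha}$, so that $m\ge r^4$ for large $n$. Summation by parts gives
\[
\sum_xf(x/r)L_iu_n(x)=mr^{d-2}\Big(\int f\,\tr(A_iD^2\Phi)+o(1)\Big).
\]
Since $\sum_eM^i_{y,e}=0$, the noise contributes
\[
\sum_{y,e}M^i_{y,e}(u_n(y))\Big(f\big(\tfrac{y+e}r\big)-f\big(\tfrac yr\big)\Big)=O\big(r^{d-1}\sqrt{m\log m}\big)=o(mr^{d-2}).
\]
The assertion about the planar model follows from Lemma~\ref{l.explicit} below. \qed

\section{Proofs of Theorems \ref{t.planar} and \ref{t.range}}\label{s.planar}

\subsection{An explicit fundamental solution}

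In the planar model $2A_1=\operatorname{diag}(p,1-p)$ and $2A_2=\operatorname{diag}(1-p,p)$. Remark~\ref{r.srw} covers $p=\frac12$, so let $p<\frac12$. Put $\theta=\arcsin\sqrt p$ and $\beta=\tan\theta<1$.

\begin{lemma}\label{l.explicit}
We have $\alpha=\frac\pi{2\theta}-2$. A fundamental solution is given by
\[
\Phi_0(x,y)=\operatorname{Re}\,(x+\mathrm i\beta y)^{-\alpha}\qquad\text{for }x\ge|y|,
\]
extended by the symmetries of the square. In $\{|x|>|y|\}$ we have $\tr(A_1D^2\Phi_0)=0<\tr(A_2D^2\Phi_0)$. In $\{|y|>|x|\}$ the two operators exchange roles.
\end{lemma}

\begin{proof}
Define $\alpha>0$ by the formula. Write $x+\mathrm i\beta y=se^{\mathrm i\phi}$, so that the sector $x\ge|y|$ is $|\phi|\le\theta$. There $\Phi_0=s^{-\alpha}\cos\alpha\phi>0$, and
\begin{align*}
\partial_x\Phi_0&=-\alpha s^{-\alpha-1}\cos\big((\alpha+1)\phi\big),&
\partial_y\Phi_0&=-\alpha\beta s^{-\alpha-1}\sin\big((\alpha+1)\phi\big),\\
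\partial_{xx}\Phi_0&=\alpha(\alpha+1)s^{-\alpha-2}\cos\big((\alpha+2)\phi\big),&
\partial_{yy}\Phi_0&=-\beta^2\partial_{xx}\Phi_0 .
\end{align*}
The claims about the two traces follow from $\beta^2=p/(1-p)$ and $(\alpha+2)\theta=\pi/2$.

On the diagonal $\phi=\theta$, both pure second derivatives vanish, and both first derivatives equal $-\alpha s^{-\alpha-1}\sin\theta$. So the extension by reflection is $C^2$. It is a positive homogeneous solution of $F(D^2\Phi_0)=0$, and hence a fundamental solution.
\end{proof}

\subsection{Proof of Theorem \ref{t.planar}}

The shape theorem and the value $\chi=1/(4+\alpha)=2\theta/(\pi+4\theta)$ follow from Theorem~\ref{t.main} and Lemma~\ref{l.explicit}.

It remains to let $p\to0$. In this proof the constants $c,C$ do not depend on $p$, which is taken small. We have $p\alpha^2\asymp1$, $\alpha\beta^2\to0$ and $\cos\alpha\theta=\sin2\theta\asymp\alpha^{-1}$. Therefore
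\begin{equation}\label{e.square}
c\alpha^{-1}\|z\|_\infty^{-\alpha}\le\Phi_0(z)\le\|z\|_\infty^{-\alpha}.
\end{equation}
Also $c\le\kappa\le C/p$. The lower bound comes from Lemma~\ref{l.H} and \eqref{e.var} with $j=2$. The upper bound comes from \eqref{e.rep} and \eqref{e.res}, whose prefactor is $O(1/p)$ by Lemma~\ref{l.lin}(i).

Rescale $w$ by (P1) so that $w/\Phi_0\to1$ at the origin. This replaces $\Omega_p$ by a dilate. Fix $\eps\in(0,1)$. By (P2) and comparison, $w\le\Phi_0$. Once $(1+\eps)^{-\alpha}\le c_0\eps^4$, property (P3) and \eqref{e.square} give $w(z)=0$ for $\|z\|_\infty\ge1+2\eps$.

For the other inclusion let $b\ge1$, and consider $\Psi=\Phi_0-b\Phi_0^{1/2}$ on $\{\Phi_0>b^2\}\subset[-1,1]^2$. The chain rule, as in Lemma~\ref{l.barrier}, gives
\[
F(D^2\Psi)\ge\frac{bp\alpha^2}{8|z|^2}\,\Phi_0^{1/2}\ge cb\,\Phi_0^{1/2}.
\]
Concavity and homogeneity give $H(Q,t)\ge F(Q)-\kappa t$ for $t\ge0$. So $\Psi$ is a subsolution of \eqref{e.pde} for $b=C/p$. Compare it with $w_\vartheta$ and let $\vartheta\downarrow1$. This gives $w\ge\Psi>0$ on $\{\Phi_0>b^2\}$. By \eqref{e.square}, for small $p$ this set contains every $z\ne0$ with $\|z\|_\infty\le1-\eps$. \qed

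\subsection{Proof of Theorem \ref{t.range}}

The first assertion follows from Theorem~\ref{t.main} and Lemma~\ref{l.alpha}. For $d=2$ the second follows from Theorem~\ref{t.planar}.

For $d\ge3$, let the two species choose their coordinate axes with probabilities proportional to $(p,1-p,\dots,1-p)$ and $(1-p,p,\dots,p)$. Write $\alpha_d(p)$ for the resulting value of $\alpha$, so that $\alpha_d(\frac12)=d-2$.

This function is continuous on $(0,\frac12]$. Indeed, it is locally bounded, since \cite{ASS} bounds $\alpha$ in terms of the ellipticity constants. If $p_j\to p$, the fundamental solutions with maximum $1$ on the unit sphere have a locally uniform subsequential limit, by the H\"older estimates of \cite{CC}. This limit is a nonzero, nonnegative homogeneous solution for the parameter $p$. By uniqueness its degree is $-\alpha_d(p)$.

Let $p<\frac12$. The formulas in Lemma~\ref{l.explicit} show that $\partial_y\Phi_0\le0$ for $y\ge0$. So $\psi(z)=\Phi_0(z_1,|z'|)$, where $z'=(z_2,\dots,z_d)$, satisfies $\Delta_{z'}\psi\le\partial_{yy}\Phi_0$, and hence $F(D^2\psi)\le0$. Comparison outside $D_1$ gives $\Phi\le C\psi$ there. Thus $\alpha_d(p)\ge\alpha_2(p)\to\infty$ as $p\to0$. The intermediate value theorem completes the proof. \qed

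\section{Open Questions}\label{s.open}

\subsection{The planar shapes}
The exponent $\chi(p)$ is explicit, but for $p<\frac12$ we know $H$ only as a limit. Is there an explicit description of $\Omega_p$? Is its boundary smooth? How large are the fluctuations of the cluster around it?

\subsection{Deterministic firing}
In the deterministic network of \cite{BL}, the Gaussian noise is replaced by bounded rounding errors. When $\alpha>0$, balancing these against $n|x|^{-\alpha-2}$ suggests the radius $n^{1/(2+\alpha)}$. Is there a scaling limit at this radius, and does it have fractal structure like the abelian sandpile?

\subsection{Drift}
Our walks have mean zero. Which growth rates and shapes occur when the species have drifts?

\begin{thebibliography}{99}
\bibitem{AL} S. Armstrong and J. Lin, Optimal quantitative estimates in stochastic homogenization for elliptic equations in nondivergence form, \emph{Arch. Ration. Mech. Anal.} 225 (2017).
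\bibitem{ASS} S. N. Armstrong, B. Sirakov and C. K. Smart, Fundamental solutions of homogeneous fully nonlinear elliptic equations, \emph{Comm. Pure Appl. Math.} 64 (2011). Numbering as in arXiv:0910.4002.
\bibitem{AZ} S. N. Armstrong and O. Zeitouni, Local asymptotics for controlled martingales, \emph{Ann. Appl. Probab.} 26 (2016).
\bibitem{BL} B. Bond and L. Levine, Abelian networks I. Foundations and examples, \emph{SIAM J. Discrete Math.} 30 (2016).
\bibitem{BR} A. Bou-Rabee, Convergence of the random Abelian sandpile, \emph{Ann. Probab.} 49 (2021).
\bibitem{CC} L. A. Caffarelli and X. Cabr\'e, \emph{Fully Nonlinear Elliptic Equations}, Amer. Math. Soc., 1995.
\bibitem{CDS} L. Caffarelli, D. De Silva and O. Savin, Two-phase anisotropic free boundary problems and applications to the Bellman equation in 2D, \emph{Arch. Ration. Mech. Anal.} 228 (2018).
\bibitem{CSW} L. A. Caffarelli, P. E. Souganidis and L. Wang, Homogenization of fully nonlinear, uniformly elliptic and parabolic partial differential equations in stationary ergodic media, \emph{Comm. Pure Appl. Math.} 58 (2005).
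\bibitem{CGHL} E. Candellero, S. Ganguly, C. Hoffman and L. Levine, Oil and water: a two-type internal aggregation model, \emph{Ann. Probab.} 45 (2017). Numbering as in arXiv:1408.0776, August 2014.
\bibitem{CST} E. Candellero, A. Stauffer and L. Taggi, Abelian oil and water dynamics does not have an absorbing-state phase transition, \emph{Trans. Amer. Math. Soc.} 374 (2021).
\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, \emph{Bull. Amer. Math. Soc.} 27 (1992).
\bibitem{E} L. C. Evans, The perturbed test function method for viscosity solutions of nonlinear PDE, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 111 (1989).
\bibitem{KT} H.-J. Kuo and N. S. Trudinger, Linear elliptic difference inequalities with random coefficients, \emph{Math. Comp.} 55 (1990).
\bibitem{La} G. F. Lawler, Estimates for differences and Harnack inequality for difference operators coming from random walks with symmetric, spatially inhomogeneous, increments, \emph{Proc. London Math. Soc.} 63 (1991).
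\bibitem{LBG} G. F. Lawler, M. Bramson and D. Griffeath, Internal diffusion limited aggregation, \emph{Ann. Probab.} 20 (1992).
\bibitem{PS} W. Pegden and C. K. Smart, Convergence of the Abelian sandpile, \emph{Duke Math. J.} 162 (2013).
\bibitem{PPS} Y. Peres, S. Popov and P. Sousi, On recurrence and transience of self-interacting random walks, \emph{Bull. Braz. Math. Soc.} 44 (2013).
\end{thebibliography}

\end{document}
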